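# Tsen's Theorem for Open Riemann Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a connected non-compact Riemann surface. We prove that its field of meromorphic functions is quasi-algebraically closed. More precisely, homogeneous polynomials with meromorphic coefficients have a nontrivial common holomorphic zero on all of $X$ as soon as the number of unknowns exceeds the sum of the degrees. The system may be arbitrarily degenerate, $X$ may have infinite genus, and the coefficients may grow arbitrarily fast. We first deform the system to locate a rationally connected variety inside its zero set. We then show that every such variety has a point over the field of meromorphic functions.

## 1. Introduction

A field is $\boldsymbol{C_i}$ if every form of degree $d$ in more than $d^i$ unknowns has a nontrivial zero. Tsen's theorem says that the field of meromorphic functions on a **compact** Riemann surface is $C_1$, and Lang proved the same for meromorphic germs at a point [Lan52]. Between these two cases lies the field $\mathcal M(X)$ of meromorphic functions on an **open** Riemann surface $X$, such as the plane or the disc.

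A theorem of M. Artin (see [Gur88]) shows that $\mathcal M(X)$ and its finite extensions have trivial Brauer group. This handles quadratic forms and reduced norms. However, the $C_1$ property is strictly stronger in general [Ax65]. To our knowledge, it has remained open for $\mathcal M(X)$, even when $X=\mathbb C$. We settle it here for every $X$.

Two difficulties arise. First, Tsen's proof counts coefficients, and there are now infinitely many. One can truncate the coefficients and apply his theorem, but the degrees of the resulting solutions are unbounded and need not give a nonzero limit. Second, all the zeros of a form may be singular, so that no implicit function theorem applies to the given equations.

We treat the second difficulty by moving the system $F$ in a pencil $F-sF^*$ through a nondegenerate system, and keeping only the limit of the zero sets as $s\to0$. This is a standard device in elimination theory [Can90, Roj99]. Kollár used it to find geometrically irreducible subvarieties [Kol07], and Hogadi and Xu showed that the limit contains a rationally connected one [HX09].

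We treat the first difficulty by starting from a solution that is merely smooth, and cancelling its failure to be holomorphic with many small rational curves. The idea of such **grafting** comes from Donaldson's approximation of instantons [Don93] and Gournay's Runge theorem for pseudo-holomorphic maps [Gou12]. It is also an analytic relative of the combs of [KMM92]. We use none of their estimates. Our version reduces to a semilinear $\bar\partial$-equation with bounded, rapidly oscillating coefficients, which Schauder's theorem solves.

The closest work on the existence of sections is the theorem of Graber, Harris and Starr [GHS03], which concerns algebraic families. Related approximation problems are studied by Benoist and Wittenberg [BW21] and by Alarcón and Forstnerič [AF25]. We also recall later work of Benoist and Wittenberg on rationally *simply* connected varieties, which for hypersurfaces means the smooth case with roughly $d^2$ unknowns. We have not checked its exact statements, and nothing below depends on it.

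Section 2 states our results and Section 3 gives three examples. Section 4 contains the algebraic geometry we need. The proofs are completed in Section 5, and Section 6 records what our method leaves open.

## 2. Summary of Main Results

Throughout, $X$ is a connected non-compact Riemann surface, $\mathcal O(X)$ is its ring of holomorphic functions, and $K:=\mathcal M(X)$. By the Weierstrass theorem, every divisor on $X$ is principal and $K$ is the fraction field of $\mathcal O(X)$.

### 2.1. Forms of Low Degree

**Main Theorem 1.** *Let $f_1,\dots,f_r\in K[u_1,\dots,u_N]$ be homogeneous of positive degrees $d_1,\dots,d_r$, with*
$$d_1+\cdots+d_r<N .$$
*Then there are $u_1,\dots,u_N\in\mathcal O(X)$, with no common zero on $X$, such that $f_i(u_1,\dots,u_N)=0$ for all $i$. In particular, $\mathcal M(X)$ is a $C_1$ field.*

**Remark 1.** The bound on $N$ is optimal for every $X$ and every list of degrees (see Section 3.1).

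**Corollary 1.** *Every extension of $K$ of transcendence degree $m$ is $C_{m+1}$, and $K((t))$ is $C_2$.*

**Corollary 2.** *For every nonempty connected subset $A\subseteq X$, the field of germs of meromorphic functions along $A$ is $C_1$.*

For instance, Corollary 2 covers quotients of complex-valued real-analytic functions on an interval.

### 2.2. The Main Geometric Result

Let $k$ be a field of characteristic zero. A projective $k$-variety is **rationally connected** if it is geometrically integral and, over an uncountable algebraically closed extension of $k$, two general points lie on an irreducible rational curve. This property is birationally invariant.

**Main Theorem 2.** *Every smooth projective rationally connected variety over $\mathcal M(X)$ has an $\mathcal M(X)$-point.*

## 3. Examples

### 3.1. The Number of Unknowns

Choose $h\in\mathcal O(X)$ with a simple zero at a point $a$. The form
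$$u_1^d+hu_2^d+\cdots+h^{d-1}u_d^d$$
has no nontrivial zero over $K$, because the orders at $a$ of its nonzero terms are distinct modulo $d$. Taking such forms in disjoint sets of unknowns gives a system with $N=\sum d_i$ and no nontrivial zero.

### 3.2. A Degenerate Quartic

With the same $h$, let $q_1,q_2$ be quadratic forms in five unknowns, and put $f=q_1^2-hq_2^2$. Since $h$ is not a square, every zero of $f$ over $K$ satisfies $q_1=q_2=0$. So every such zero is a singular point of the quartic. This is why we must pass to a subvariety before doing any analysis. When $\{q_1=q_2=0\}$ is a smooth surface, it is a suitable subvariety.

### 3.3. Grafting on the Projective Line

On a bounded plane domain $\Omega$, the Cauchy–Green formula gives
$$\bar z=\frac1\pi\int_\Omega\frac{dA(w)}{z-w}+(\text{a holomorphic function}).$$
Replace the integral by its Riemann sum over the lattice $3\delta\,\mathbb Z[i]$. We obtain a holomorphic map to $\mathbb P^1$ with a pole of residue $9\delta^2/\pi$ at each lattice point of $\Omega$. Near each pole, this map runs once over a rational curve. Section 5 carries out the same construction when the target is nonlinear and varies with $z$.

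## 4. Degenerations and Rational Curves

A morphism $g:\mathbb P^1\to Y$ to a smooth variety is **very free** if $g^*T_Y$ is ample. In that case $H^1(g^*T_Y(-1))=H^1(g^*T_Y(-2))=0$. We use the following published facts, all in characteristic zero.

**(a)** Smooth Fano varieties are rationally connected [Cam92, KMM92].

**(b)** Let $Z\to C$ be a dominant projective morphism from a $k$-variety to a smooth curve, with rationally connected generic fiber. Then the fiber over any $k$-point of $C$ contains a rationally connected $k$-subvariety [HX09, Thm. 1.2].

**(c)** A smooth projective rationally connected variety over $\mathbb C((t))$ has a rational point. This is a consequence of [GHS03]; see [CT11, Thm. 7.5].

**(d)** A smooth projective rationally connected complex variety of positive dimension is simply connected and has a very free curve through every point. Rational connectedness is an open condition in smooth projective families [Kol96, IV.3], [Deb01, Ch. 4].

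**(e)** Let $\mathcal Y\to B$ be smooth and projective, and let $g:\mathbb P^1\to\mathcal Y_b$ satisfy $H^1(g^*T_{\mathcal Y_b}(-1))=0$. Then evaluation at $0$, from the scheme of morphisms of $\mathbb P^1$ into fibers to $\mathcal Y$, is smooth at $g$ [Kol96, II.1.7, II.3.5].

Our first lemma removes all degeneracy from the equations.

**Lemma 1.** *Let $F=(f_1,\dots,f_r)$ be forms over a field $k$ of characteristic zero, of positive degrees with $\sum d_i<N$. Then some smooth projective rationally connected $k$-variety admits a $k$-morphism to $\{F=0\}\subseteq\mathbb P^{N-1}_k$.*

**Proof.** We have $r\le N-1$. If $r=N-1$, then all the forms are linear and we can take a point. So assume $r<N-1$.

By Bertini's theorem, there is a system $F^*$ over $k$, of the same degrees, defining a smooth complete intersection. Consider the pencil $F-sF^*$ with $s\in\mathbb P^1$. The zeros at which the Jacobian has rank less than $r$ form a closed subset of $\mathbb P^{N-1}\times\mathbb P^1$. Its image in $\mathbb P^1$ is closed and misses $s=\infty$.

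Hence the generic member of the pencil is a smooth complete intersection of positive dimension. It is Fano because $\sum d_i<N$, so it is rationally connected by (a).

Let $Z\subseteq\mathbb P^{N-1}\times\mathbb A^1$ be the closure of this generic member. Its fiber over $s=0$ lies in $\{F=0\}$. By (b), that fiber contains a rationally connected $k$-subvariety. Take a projective resolution of this subvariety. ∎

We next turn a variety over $K$ into a complex manifold over $X$.

**Lemma 2.** *Let $Y\subseteq\mathbb P^m_K$ be smooth, projective and rationally connected, of dimension $n\geq1$. There are a complex manifold $W$, a holomorphic map $\pi:W\to X$, and a closed discrete set $\Sigma\subset X$ with the following properties.*

0. *A holomorphic section of $\pi$ over $X$ determines a $K$-point of $Y$.*
1. *Over $X\setminus\Sigma$, the map $\pi$ is a proper submersion whose fibers are connected, simply connected, and of dimension $n$.*
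2. *Every point of $\Sigma$ has a neighborhood over which $\pi$ has a holomorphic section.*
3. *Every $w_0\in\pi^{-1}(X\setminus\Sigma)$ has a neighborhood $\mathcal N$ and holomorphic maps $\Psi_1,\dots,\Psi_n:\mathcal N\times\mathbb P^1\to\pi^{-1}(X\setminus\Sigma)$ such that*
$$\pi(\Psi_j(w,t))=\pi(w),\qquad \Psi_j(w,0)=w,$$
*and the vectors $\partial_t\Psi_j(w_0,0)$ form a basis of the tangent space to the fiber at $w_0$.*

**Proof.** The variety $Y$ descends to a closed subscheme $\mathcal Y\subseteq\mathbb P^m_R$, for some finitely generated $\mathbb C$-algebra $R\subset K$. After localizing $R$, we may assume that $B=\operatorname{Spec}R$ is smooth and that $\mathcal Y\to B$ is smooth. By (d), we may also assume that its fibers are rationally connected.

Let $\Sigma$ be the set of poles of a finite set of generators of $R$. Evaluating these generators gives a holomorphic map $\beta:X\setminus\Sigma\to B(\mathbb C)$. Let $W^\circ\subseteq(X\setminus\Sigma)\times\mathbb P^m$ be the pullback of $\mathcal Y$ under $\beta$.

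Clearing denominators in the equations of $\mathcal Y$ gives an analytic subset of $X\times\mathbb P^m$ that agrees with $W^\circ$ over $X\setminus\Sigma$. So the closure $\overline W$ of $W^\circ$ is analytic. Let $W\to\overline W$ be a proper resolution that is an isomorphism over the smooth locus [Wło09], and let $\pi$ be the projection to $X$.

*Property 0.* A section gives a holomorphic map $X\to\mathbb P^m$. The ratios of its coordinates are meromorphic functions satisfying the equations of $Y$.

*Property 1.* This follows from (d).

*Property 2.* Let $t$ be a local coordinate centered at $a\in\Sigma$. By (c), $Y$ has a $\mathbb C((t))$-point. Scale its coordinates so that they lie in $\mathbb C[[t]]$ and one of them equals $1$. Artin approximation [Art68] then gives a convergent solution, that is, a local section of $\overline W\to X$. This section lies in $W^\circ$ away from $a$, so it lifts to the proper modification $W$.

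*Property 3.* Let $y\in\mathcal Y_b$ be the point corresponding to $w_0$. By (d), there is a very free $g:\mathbb P^1\to\mathcal Y_b$ with $g(0)=y$. The scheme of morphisms sending $0$ to $y$ is smooth at $g$, with tangent space $H^0(g^*T(-1))$.

On this scheme, consider the map sending a morphism to its derivative at $0$. Its differential at $g$ is the evaluation
$$H^0(g^*T(-1))\longrightarrow g^*T(-1)|_0\cong T_y\mathcal Y_b,$$
which is onto because $H^1(g^*T(-2))=0$. So the derivatives of nearby very free curves fill an open subset of $T_y\mathcal Y_b$.

Choose $n$ such curves with independent derivatives. By (e), evaluation at $0$ has a local holomorphic section through each of them. Pulling these sections back under $\beta$ gives the maps $\Psi_j$. ∎

## 5. Grafting and the Proofs of Our Main Theorems

Fix a holomorphic immersion $z:X\to\mathbb C$, which exists by [GN67]. It is a local coordinate at every point. We write $\bar\partial=\partial/\partial\bar z$ and use the area measure pulled back by $z$. Let $B_\rho\subset\mathbb C^n$ be the open ball of radius $\rho$ about $0$.

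### 5.1. An Averaging Lemma

**Lemma 3.** *Let $\Omega\Subset X$ be a smoothly bounded domain. Let $g$ and $g_\delta$ (for small $\delta>0$) be maps $\Omega\times B_\rho\to\mathbb C^n$, measurable in the first variable. Suppose that, for some constant $M$:*

1. *each $g_\delta$ is bounded by $M$ and is $M$-Lipschitz in the second variable;*
2. *for every continuous $\eta:\overline\Omega\to B_\rho$, we have $g_\delta(\cdot,\eta)\to g(\cdot,\eta)$ weakly in $L^4(\Omega)$ as $\delta\to0$;*
3. *$|g(x,\eta)|\le M|\eta|^2$.*

*Then for every $\kappa>0$ and all sufficiently small $\delta$, there is $\eta\in W^{1,4}(\Omega)$ with $\|\eta\|_\infty\le\kappa$ and $\bar\partial\eta=g_\delta(\cdot,\eta)$.*

**Proof.** For $h\in L^4(\Omega)$, let $v\in W^{2,4}(\Omega)$ solve $4\bar\partial\partial_zv=h$ with zero boundary values. Put $Th:=4\partial_zv$, so that $\bar\partial Th=h$. The operator $T:L^4\to W^{1,4}$ is bounded. It is therefore compact as a map to $C(\overline\Omega)$.

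Let $c$ be the norm of $T:L^\infty\to C(\overline\Omega)$. We may decrease $\kappa$ so that $\kappa<\rho$ and $cM\kappa\le\frac12$. Define
$$\mathcal K:=\overline{\{Th:\|h\|_\infty\le M\}}\ \cap\ \{\eta:\|\eta\|_\infty\le\kappa\}\ \subset\ C(\overline\Omega,\mathbb C^n).$$
This set is nonempty, convex and compact.

Put $\Phi_\delta(\eta):=T(g_\delta(\cdot,\eta))$ and $\Phi(\eta):=T(g(\cdot,\eta))$. By (2) and the compactness of $T$, we have $\Phi_\delta\to\Phi$ pointwise on $\mathcal K$. By (1), the maps $\Phi_\delta$ have a common Lipschitz constant. So the convergence is uniform on $\mathcal K$.

By (3), $\|\Phi(\eta)\|_\infty\le cM\kappa^2\le\kappa/2$ on $\mathcal K$. Hence $\Phi_\delta(\mathcal K)\subseteq\mathcal K$ for small $\delta$. Schauder's theorem gives a fixed point of $\Phi_\delta$, and this is the required solution. ∎

### 5.2. Enlarging the Domain of a Solution

Let $\pi:W\to X$ be as in Lemma 2, and fix a complete Riemannian metric on $W$.

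**Lemma 4.** *Let $C\subset X$ be compact (possibly empty), and let $u$ be a holomorphic section of $\pi$ near $C$. Let $\Omega\Subset X$ be a smoothly bounded domain containing $C$, and let $\varepsilon>0$. Then there is a holomorphic section $\tilde u$ over $\Omega$ with $\operatorname{dist}(\tilde u,u)<\varepsilon$ on $C$.*

**Proof.** Fix a domain $\Omega_1$ with $\Omega\Subset\Omega_1\Subset X$.

**Step 1: A smooth section.** Choose a compact, smoothly bounded neighborhood $C'$ of $C$ inside the domain of $u$, with $\partial C'\cap\Sigma=\emptyset$. Around each point of $\Sigma\setminus C'$, choose a closed disc carrying a holomorphic section, using property 2. We take these discs to be locally finite, pairwise disjoint, and disjoint from $C'$. Let $E$ be the union of $C'$ and the discs. We then have a section over $E$.

By property 1 and Ehresmann's theorem, $\pi$ is a fiber bundle with connected, simply connected fiber over $X\setminus\operatorname{int}E$. This base has real dimension two, so the section extends from $\partial E$ cell by cell.

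After smoothing, we obtain a smooth section $s:X\to W$ that equals $u$ near $C$ and is holomorphic on an open set $U_0\supseteq C\cup\Sigma$. The map $\pi$ is a submersion along $s(X)$. Over $X\setminus\Sigma$ this is property 1, and over $U_0$ it follows from $\pi\circ s=\mathrm{id}$.

**Step 2: Coordinates along $s$.** Let $T_\pi$ be the bundle of tangent vectors to the fibers. Choose a smooth complex trivialization of $s^*T_\pi$, which exists since $X$ is an open surface.

In holomorphic coordinates $(z,w)$ near a point of $s(\overline\Omega_1)$, consider the function
$$\ell_\alpha(z,w)=P_\alpha(z)\,\big(w-w(s(z))\big),$$
where the matrix $P_\alpha(z)$ expresses the trivialization. Combine finitely many of these functions by a partition of unity **on $X$**. The result $\ell$ is smooth, holomorphic on each fiber, and zero along $s$. Its fiber derivative along $s$ is the chosen trivialization.

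Inverting $(\pi,\ell)$ gives, for some $\rho>0$, a smooth open embedding over $X$,
$$\Theta:\Omega_1\times B_\rho\to W,\qquad \Theta(x,0)=s(x),$$
which is holomorphic in its second variable $\xi$.

For a continuous section $\sigma$ of class $W^{1,4}$ with values in the submersion locus, the expression $\partial w(\sigma)/\partial\bar z$ defines a vector $\bar\partial\sigma\in T_\pi$. By Weyl's lemma, $\sigma$ is holomorphic if and only if $\bar\partial\sigma=0$ almost everywhere. For $\sigma(x)=\Theta(x,\xi(x))$, the chain rule gives
$$\bar\partial\sigma=\Theta_\xi\cdot\big(\bar\partial\xi-a(x,\xi)\big),\qquad a:=-\Theta_\xi^{-1}\,\bar\partial_x\Theta. \tag{1}$$
The function $a$ is smooth and is holomorphic in $\xi$. Moreover $a(x,0)=0$ for $x\in U_0\cap\Omega_1$.

**Step 3: Choosing the rational curves.** Let $\Psi$ be one of the families in property 3, and write $\partial_w\Psi$ for its derivative along the fiber. This derivative is the identity at $t=0$. So for small $t$ we can define $V(x,\xi,t)\in\mathbb C^n$ by
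$$\partial_t\Psi=\partial_w\Psi\cdot\Theta_\xi\cdot V\qquad\text{at }w=\Theta(x,\xi). \tag{2}$$
The function $V$ is smooth and is holomorphic in $(\xi,t)$.

The set $S:=\overline\Omega\setminus U_0$ is compact and disjoint from $C\cup\Sigma$. By property 3, near each point of $S$ there are $n$ families whose vectors $V(x,0,0)$ form a basis of $\mathbb C^n$. Expand $-a(x,0)$ in these bases and use a partition of unity. We obtain finitely many

- open sets $U_1,\dots,U_J\Subset\Omega_1\setminus(C\cup\Sigma)$, on each of which $z$ is injective,
- families $\Psi_1,\dots,\Psi_J$, with associated functions $V_1,\dots,V_J$,
- smooth complex functions $c_j$ with compact support in $U_j$,

such that
$$b(x,\xi):=a(x,\xi)+\sum_{j=1}^Jc_j(x)V_j(x,\xi,0)\quad\text{satisfies}\quad b(x,0)=0\ \text{ on }\overline\Omega. \tag{3}$$
If $S$ is empty, $s$ is already the required section, so we may assume $J\geq1$.

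After shrinking the neighborhoods and $\rho$, we may assume that $\Psi_j$ is defined on $\Theta(U_j\times B_\rho)\times\mathbb P^1$. We may also assume that $a$ and the $V_j$ have bounded values and first derivatives, for $|t|$ below a fixed constant.

**Step 4: Placing the curves.** Consider the points $x\in X$ with $z(x)=3\delta(k+il)$, where $k,l\in\mathbb Z$. Give such a point the **type** $j\in\{1,\dots,J\}$ with $j\equiv k\pmod J$. Keep only the finitely many points $x_\nu$ at which the function $c_j$ of their own type is nonzero.

Put $\zeta=z-z(x_\nu)$, and let $D_\nu$ be the coordinate disc $|\zeta|<\delta$ about $x_\nu$. For small $\delta$, the discs $D_\nu$ are pairwise disjoint, and $D_\nu\subset U_j$ when $x_\nu$ has type $j$.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac34,\infty)$. On a disc $D_\nu$ of type $j$, define
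$$\tau:=\frac{9J}{\pi}\,\delta^2c_j(x_\nu)\,\frac{\chi(|\zeta|^2/\delta^2)}{\zeta}.$$
For $|\zeta|<\delta/2$, this is a holomorphic map to $\mathbb P^1$. For $\delta/2\le|\zeta|<\delta$, we have $\tau=O(\delta)$ uniformly in $\nu$, and $\tau$ vanishes near $\partial D_\nu$.

Define $m_{j,\delta}$ to be zero outside the discs of type $j$, and on each such disc set
$$m_{j,\delta}:=-\frac{9J}{\pi}\,c_j(x_\nu)\,\chi'(|\zeta|^2/\delta^2).$$
Then $m_{j,\delta}=-\bar\partial\tau$ on $D_\nu\setminus\{x_\nu\}$. These functions are bounded independently of $\delta$, and
$$\int_{D_\nu}m_{j,\delta}=9J\delta^2c_j(x_\nu).$$
In the coordinate $z$, the points of type $j$ form a translate of a lattice of covolume $9J\delta^2$. Testing against continuous functions therefore gives Riemann sums, and we conclude that
$$m_{j,\delta}\longrightarrow c_j\quad\text{weakly in }L^4(\Omega). \tag{4}$$

Finally, put
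$$b_\delta(x,\xi):=a(x,\xi)+\sum_{j=1}^Jm_{j,\delta}(x)\,V_j(x,\xi,\tau(x)).$$
This is well defined for small $\delta$, since $\tau=O(\delta)$ wherever some $m_{j,\delta}$ is nonzero.

**Step 5: Solutions of $\bar\partial\xi=b_\delta(x,\xi)$ give holomorphic sections.** Suppose $\xi\in W^{1,4}(\Omega)$ takes values in $B_{\rho/2}$ and solves this equation. Put $\sigma(x)=\Theta(x,\xi(x))$, and define
$$\tilde u(x):=\begin{cases}\Psi_j(\sigma(x),\tau(x))&\text{if $x$ lies in a disc of type $j$},\\ \sigma(x)&\text{otherwise.}\end{cases}$$
Since $\Psi_j(w,0)=w$, this is a continuous section over $\Omega$. It is locally of class $W^{1,4}$ away from the centers $x_\nu$. We check that it is holomorphic.

- Outside the discs, $b_\delta=a$. So $\bar\partial\tilde u=\bar\partial\sigma=0$ by (1).
- On an inner disc $|\zeta|<\delta/2$, we again have $b_\delta=a$. So $\sigma$ and $\tau$ are both holomorphic there, and hence so is $\tilde u$.
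- On an annulus $\delta/2\le|\zeta|<\delta$ of type $j$, equations (1) and (2) give
$$\begin{aligned}\bar\partial\tilde u&=\partial_w\Psi_j\cdot\bar\partial\sigma+\partial_t\Psi_j\cdot\bar\partial\tau\\&=\partial_w\Psi_j\cdot\Theta_\xi\cdot\big(\bar\partial\xi-a-m_{j,\delta}V_j\big)=0.\end{aligned}$$

So $\tilde u$ is holomorphic on $\Omega$. No disc meets $C$, so on $C$ we have $\tilde u=\Theta(x,\xi(x))$ and $u=\Theta(x,0)$. It remains to find solutions with $\|\xi\|_\infty$ arbitrarily small.

**Step 6: Solving the equation.** Let $L(x):=\partial_\xi b(x,0)$, a smooth matrix function on $\Omega_1$. The operator $\bar\partial-L$ defines a holomorphic structure on $\Omega_1\times\mathbb C^n$. Holomorphic vector bundles on open Riemann surfaces are trivial [For81, §30]. So there is a smooth $G:\Omega_1\to\mathrm{GL}_n(\mathbb C)$ with $\bar\partial G=LG$.

Substituting $\xi=G\eta$ turns our equation into $\bar\partial\eta=g_\delta(x,\eta)$, where
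$$g_\delta(x,\eta):=G^{-1}\big(b_\delta(x,G\eta)-LG\eta\big).$$
Define $g$ in the same way, with $b$ in place of $b_\delta$. Restrict $\eta$ to a ball small enough that $|G\eta|<\rho/2$ on $\overline\Omega$.

We verify the hypotheses of Lemma 3.

1. The required bounds follow from Step 3 and the uniform boundedness of the $m_{j,\delta}$.
2. Replacing $V_j(x,G\eta,\tau)$ by $V_j(x,G\eta,0)$ changes $g_\delta$ by $O(\delta)$. Weak convergence then follows from (4), since it is preserved under multiplication by a fixed bounded function.
3. The quadratic bound follows from (3), the definition of $L$, and the holomorphy of $b$ in $\xi$.

Lemma 3 now provides solutions of arbitrarily small supremum norm. By Step 5, this completes the proof. ∎

### 5.3. The Proof of Main Theorem 2

If $Y$ has dimension zero, then it is a single $K$-point. Otherwise, take $\pi:W\to X$ from Lemma 2.

Exhaust $X$ by compact sets $C_1\subset C_2\subset\cdots$, each contained in the interior of the next. Lemma 4 with $C=\emptyset$ gives a holomorphic section $u_1$ near $C_1$. Applying Lemma 4 repeatedly gives holomorphic sections $u_k$ near $C_k$ with
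$$\operatorname{dist}(u_{k+1},u_k)<2^{-k}\quad\text{on }C_k.$$
The metric on $W$ is complete, so the $u_k$ converge locally uniformly on $X$. Their limit is a holomorphic section of $\pi$. By property 0, it determines a $K$-point of $Y$. ∎

### 5.4. The Proofs of Main Theorem 1 and the Corollaries

**Proof of Main Theorem 1.** By Lemma 1, a smooth projective rationally connected $K$-variety maps to the zero set of $(f_1,\dots,f_r)$. By Main Theorem 2, this variety has a $K$-point. Its image is a nonzero solution $(v_1,\dots,v_N)\in K^N$.

Choose $h\in K$ with $\operatorname{ord}_xh=\min_i\operatorname{ord}_xv_i$ at every $x\in X$. Then the functions $u_i:=v_i/h$ are holomorphic, have no common zero, and solve the system. ∎

**Proof of Corollary 1.** Apply the transition theorems of Lang and Nagata [Lan52, Nag57] and of Greenberg [Gre66] to the $C_1$ field $K$. ∎

**Proof of Corollary 2.** The finitely many coefficients of a form are meromorphic on a common connected open neighborhood $U$ of $A$. This $U$ is a non-compact Riemann surface, so Main Theorem 1 applies to it. ∎

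## 6. Growth and Higher Dimensions

Our proof gives no useful bound on the growth of a solution. The number of grafted curves is of order $\delta^{-2}$, and $\delta$ is chosen by a compactness argument at each stage of the exhaustion. In particular, we have not shown that equations with entire coefficients of finite order have solutions of finite order.

It is also natural to ask whether the field of meromorphic functions on a connected Stein manifold of dimension $n$ is $C_n$. We have proved only the case $n=1$. Our argument needs the grafted curves to sit over pairwise disjoint discs. In higher dimensions, the centers of these discs would be replaced by divisors, and those may meet.
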